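# The Exact Constant in the Lower Burkholder–Davis–Gundy Inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal constant in the inequality $\mathbb E[\tau^{p/2}]\le C\,\mathbb E[B^*(\tau)^p]$ for every $p>0$ and for Brownian motion in every dimension. For $0<p<2$ it is an explicit integral against a fractional derivative of the density of the exit time from the unit ball. For $p=1$ in dimension one, this gives an exact formula for a constant that Schachermayer and Stebegg had computed under unproved numerical hypotheses. We also remove these hypotheses from their main theorem and prove their conjecture on a critical first passage time.

## 1. Introduction

Let $B$ be a standard Brownian motion in $\mathbb R^d$ with $B(0)=0$, relative to a filtration $(\mathcal F(t))$ satisfying the usual conditions. Put $B^*(t)=\sup_{u\le t}|B(u)|$. By the inequalities of Burkholder, Gundy [4] and Davis [5], for each $p>0$ there is a constant $C$ such that all stopping times $\tau$ satisfy

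$$\mathbb E[\tau^{p/2}]\le C\,\mathbb E[B^*(\tau)^p].\tag{1.1}$$

We write $\widehat C_p$ for the smallest such constant. By monotone convergence it does not change if only bounded $\tau$ are allowed. For $d=1$, a time change shows that it is also the best constant in $\mathbb E[\langle Z\rangle_\infty^{p/2}]\le C\,\mathbb E[\sup_t|Z(t)|^p]$ for continuous local martingales with $Z(0)=0$.

For $p=d=1$, Burkholder [3] proved that $\sqrt3$ is optimal when jumps are allowed. Beiglböck and Siorpaes [2] obtained $3/2$ in the continuous case. The closest earlier work is that of Schachermayer and Stebegg [10]. They related $\widehat C_1$ to an ordinary integro-differential equation (OIDE) and found $\widehat C_1\approx1.27267$. Their theorem assumes properties of this equation that were only observed numerically [10, Numerical Evidence 4.1], and they left the other exponents open.

We obtain $\widehat C_p$ unconditionally. Throughout, $\alpha=p/2$. Let $T$ be the exit time of $B$ from the unit ball, and let $j_1<j_2<\dots$ be the positive zeros of the Bessel function $J_{d/2-1}$. Put

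$$k(s)=\sum_{n\ge1}e^{-j_n^2s/2},\tag{1.2}$$

and, for $0<p<2$,

$$F(x)=\mathbb E\big[(x-T)^{-\alpha};\,T<x\big],\qquad H(x)=\int_0^\infty(x+s)^{\alpha-1}k(s)\,ds.\tag{1.3}$$

**Theorem 1.1.** *Let $d\ge1$.*

*(i) If $0<p<2$, then $F$ attains its maximum at a unique point $\theta_p\in(0,\infty)$, and*

$$\widehat C_p=\frac1{F(\theta_p)}\int_0^{\theta_p}H(x)F'(x)\,dx.$$

*(ii) If $p\ge2$, then $\widehat C_p=(2z_p)^{-p/2}$, where $z_p$ is the smallest positive zero of ${}_1F_1(-\frac p2;\frac d2;\cdot)$.*

The main contribution is (i). Part (ii) completes the range of exponents. It follows from the method by which Davis [6] found the best constant with $|B(\tau)|$ in place of $B^*(\tau)$.

**Corollary 1.2.** *For $p=d=1$, the number $\theta_1$ is the maximum point of*

$$F(x)=\frac2{\sqrt x}\sum_{n\ge0}(-1)^ne^{-(2n+1)^2/(2x)},$$

*and*

$$\widehat C_1=\frac{\sqrt{2/\pi}}{F(\theta_1)}\int_0^{\theta_1}F'(x)\int_0^\infty e^{-xu^2/2}\,\frac{\tanh u}{u}\,du\,dx.$$

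Evaluating these expressions numerically gives $\theta_1\approx0.90337$ and $\widehat C_1\approx1.27266$, close to the values $0.9036$ and $1.27267$ of [10]. No proof below uses these decimals.

The number $\theta_p$ is also a critical parameter for the times

$$\rho_c=\inf\{s\ge1:\ s\ge c\,B^*(s)^2\},\qquad c>0.$$

**Theorem 1.3.** *Let $0<p<2$. There are constants $c_1,c_2>0$ such that*

$$c_1s^{-p/2}\le\mathbb P[\rho_{\theta_p}>s]\le c_2s^{-p/2},\qquad s\ge1.$$

*Moreover, $\mathbb E[\rho_c^{p/2}]<\infty$ if and only if $c<\theta_p$.*

For $p=d=1$, the cases $c\ne\theta_1$ were obtained in [10] under the numerical hypotheses. The case $c=\theta_1$ is the conjecture in [10, Remark 5.8].

In Section 2 we use the level of the maximum as a clock. Sections 3 and 4 prove the upper and lower bounds in Theorem 1.1(i), together with Theorem 1.3. Section 5 returns to the OIDE and explains the non-smooth pasting observed in [10]. Section 6 treats $p\ge2$, and Section 7 gives sharp constants for the range and the one-sided maximum.

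## 2. The Stopping Problem in the Scale of the Maximum

As in [10], it suffices to stop when the maximum is at a record. We will not, however, construct the value function. Instead we study the occupation measure of an arbitrary stopping rule.

The argument needs only a few properties of $B^*$. Let $Y$ be a continuous, non-decreasing, adapted process with $Y(0)=0$ and $Y(\infty)=\infty$. Put

$$T_a=\inf\{t:Y(t)>a\},\qquad \mathcal G_a=\mathcal F(T_a),\qquad T=T_1.$$

We call $Y$ *admissible* if the following hold.

- **(a)** For $0\le a<b$, the increment $T_b-T_a$ is independent of $\mathcal G_a$.
- **(b)** $\mathbb E[e^{-\lambda T_a}]=e^{-\Psi(a^2\lambda)}$, where $\Psi(\lambda)=\int_0^\infty(1-e^{-\lambda s})k(s)\frac{ds}s<\infty$ and $k$ is completely monotone with $k(0+)=\infty$.

In particular, $k$ is integrable near $0$, $k(\infty)=0$, and $g:=-2k'$ is strictly positive. Hats on functions denote Laplace transforms. Then

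$$\Psi'=\hat k,\qquad \int_0^\infty(1-e^{-\lambda s})g(s)\,ds=2\lambda\hat k(\lambda).$$

The process $Y=B^*$ is admissible with $k$ as in (1.2). Property (a) follows from the strong Markov property and rotational invariance. Property (b) follows from scaling and the classical formula $\mathbb E[e^{-\lambda T}]=\prod_n(1+2\lambda/j_n^2)^{-1}$; see [9]. For $d=1$, $g$ is the kernel denoted by $g$ in [10].

In Sections 2–4 we fix an admissible $Y$ and $0<p<2$. We define $F$ and $H$ by (1.3) and assume that $H$ is finite, as it is for $B^*$. Theorem 1.1(i) is a special case of the following result.

**Theorem 2.1.** *The function $F$ has a unique maximum point $\theta=\theta_p$. The smallest $C$ such that $\mathbb E[\tau^\alpha]\le C\,\mathbb E[Y(\tau)^p]$ for all stopping times $\tau$ is $\int H\,d\pi$, where*

$$\pi(dx)=\frac{F'(x)}{F(\theta)}\,\mathbf 1_{(0,\theta)}(x)\,dx.$$

We first describe $F$. We extend it by zero to the negative half-line.

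**Lemma 2.2.** *The variable $T$ has a bounded density $f$. The function $F$ is $C^1$ on $\mathbb R$, positive on $(0,\infty)$, and tends to $0$ at infinity. Its derivative $\psi=F'$ satisfies*

$$x\psi(x)=(k*\psi)(x)-\alpha F(x),\qquad x>0.\tag{2.1}$$

*There is $\theta>0$ such that $F$ is strictly increasing on $[0,\theta]$ and strictly decreasing on $[\theta,\infty)$.*

*Proof.* Since $k(0+)=\infty$, the function

$$|\mathbb E[e^{iuT}]|=\exp\Big(-\int_0^\infty(1-\cos us)k(s)\frac{ds}s\Big)$$

decays faster than any power of $|u|$. Thus $T$ has a density $f\in C^\infty(\mathbb R)$, and $f$ and $f'$ are bounded and vanish at infinity. Since $\Psi(\lambda)=o(\lambda)$ as $\lambda\to\infty$, we have $\mathbb P[T<x]>0$ for all $x>0$.

The formula $F(x)=\int_0^xf(x-s)s^{-\alpha}ds$ now gives the regularity, positivity and decay of $F$. It also gives $\psi(x)=O(x^{1-\alpha})$ and

$$\hat\psi(\lambda)=\Gamma(1-\alpha)\,\lambda^\alpha e^{-\Psi(\lambda)}.\tag{2.2}$$

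Hence $-\hat\psi'=(\hat k-\alpha/\lambda)\hat\psi$, which is (2.1).

For $\varepsilon>0$, the convolution of $f$ with $s^{-\alpha}e^{-\varepsilon s}\mathbf 1_{\{s>0\}}$ is a multiple of an infinitely divisible density. Its Lévy density is $(k(s)+(1-\alpha)e^{-\varepsilon s})/s$. The numerator is decreasing, so the law is self-decomposable. Every self-decomposable law on $\mathbb R$ is unimodal [13]. Letting $\varepsilon\downarrow0$, we see that $F$ is first non-decreasing and then non-increasing.

Suppose that $F$ is constant on an interval $(x_1,x_2)$ with $x_1>0$. Then (2.1) gives

$$\int_0^{x_1}k(x-y)\psi(y)\,dy=\alpha F(x_1)>0,\qquad x_1<x<x_2.$$

The left side is real analytic in $x>x_1$ and tends to $0$ as $x\to\infty$. This is a contradiction. ∎

In particular, $\pi$ is a probability measure. It has a bounded density, and $H(x)=O(x^{\alpha-1})$ near $0$, so $\int H\,d\pi<\infty$.

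By (a), (b) and the Lévy–Itô decomposition, $(T_a)$ is the sum of its jumps. The jumps form a $(\mathcal G_a)$-Poisson random measure with intensity

$$a^{-3}g(s/a^2)\,da\,ds.\tag{2.3}$$

We put $X_a=T_a/a^2$, which has density $f$ for every $a>0$. In logarithmic time, $X$ is the Ornstein–Uhlenbeck process associated with a self-similar additive process; see [8].

Let $A$ be a $(\mathcal G_a)$-stopping time bounded by a constant $K$. Define

$$\mu(E)=p\,\mathbb E\int_0^Aa^{p-1}\mathbf 1_E(X_a)\,da,\qquad M(x)=\mu([0,x]),\qquad N(x)=\mathbb E[A^p;\,A>0,\,X_A\le x].$$

**Lemma 2.3.** *The measure $\mu$ has total mass $\mathbb E[A^p]$, and $\mathbb E[T_A^\alpha]=\int H\,d\mu$. It has a density $m\le K^pf$, which can be chosen right-continuous on $(0,\infty)$ and such that*

$$xm(x)=(k*m)(x)-\alpha M(x)+\alpha N(x),\qquad x>0.\tag{2.4}$$

*Proof.* The total mass is immediate, and the bound on the density follows from $A\le K$. An integration by parts gives

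$$\int_0^\infty[(x+s)^\alpha-x^\alpha]g(s)\,ds=pH(x).$$

We write $T_A^\alpha$ as the sum of the jumps of $a\mapsto T_a^\alpha$ and compensate using (2.3). This yields

$$\mathbb E[T_A^\alpha]=p\,\mathbb E\int_0^Aa^{p-1}H(X_a)\,da.\tag{2.5}$$

Next apply the change of variables and compensation formulas to $a^pe^{-\lambda X_a}$, which tends to $0$ as $a\downarrow0$. We obtain

$$\lambda\hat N(\lambda)=\mathbb E\int_0^Aa^{p-1}\big(p+2\lambda X_a-2\lambda\hat k(\lambda)\big)e^{-\lambda X_a}\,da.$$

The integrand is $O(a^{p-1})$ uniformly in $\omega$, so there is no difficulty at $a=0$. Multiplying by $\alpha/\lambda$ gives

$$\alpha\hat N=\alpha\hat m/\lambda-\hat m'-\hat k\hat m.$$

Thus (2.4) holds almost everywhere. Its right side is right-continuous, because $m$ is bounded and $k$ is locally integrable. We use it to define the required version of $m$. ∎

## 3. A Comparison Principle and the Upper Bound

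Equations (2.1) and (2.4) differ only by the non-negative term $\alpha N$. The whole upper bound comes from this observation.

**Lemma 3.1.** *The ratio $M/F$ is non-decreasing on $(0,\infty)$.*

*Proof.* We have $M(x)\le K^p\,\mathbb P[T\le x]$ and $F(x)\ge x^{-\alpha}\,\mathbb P[T\le x]$. So the continuous function $r=M/F$ satisfies $r(0+)=0$.

Suppose that $r(x_1)>r(x_2)$ for some $x_1<x_2$. Then $r$ attains its maximum $\kappa>0$ over $(0,x_2]$ at a point $x_0<x_2$. The function $D=M-\kappa F$ is Lipschitz and non-positive on $[0,x_2]$. It vanishes at $0$ and at $x_0$, and it is strictly negative on a right neighbourhood of $0$. Its right derivative $D'=m-\kappa\psi$ therefore satisfies $D'(x_0)\le0$.

On the other hand, an integration by parts gives

$$(k*D')(x_0)=-\frac12\int_0^{x_0}g(x_0-y)D(y)\,dy>0.$$

The boundary terms vanish because $D(0)=D(x_0)=0$ and $sk(s)\to0$ as $s\downarrow0$. By (2.1) and (2.4),

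$$x_0D'(x_0)=(k*D')(x_0)+\alpha N(x_0)>0,$$

a contradiction. ∎

**Proposition 3.2.** *Every stopping time $\tau$ satisfies $\mathbb E[\tau^\alpha]\le\big(\int H\,d\pi\big)\,\mathbb E[Y(\tau)^p]$.*

*Proof.* Put $A=Y(\tau)\wedge K$. For $a<K$ we have $\{A\le a\}=\{\tau\le T_a\}\in\mathcal G_a$, so $A$ is a $(\mathcal G_a)$-stopping time. Moreover, $\tau\wedge T_K\le T_A$.

For $x\le\theta$, Lemma 3.1 gives

$$M(x)\le M(\theta)\frac{F(x)}{F(\theta)}\le\mathbb E[A^p]\,\pi([0,x]).$$

For $x>\theta$ the inequality between the outer terms is trivial. Since $H$ is decreasing, Lemma 2.3 yields

$$\mathbb E[(\tau\wedge T_K)^\alpha]\le\int H\,d\mu\le\mathbb E[A^p]\int H\,d\pi.$$

Now let $K\to\infty$. ∎

## 4. A Quasi-Stationary Law and Sharpness

For $x\ge0$ and $a\ge1$, put

$$T_a^x=x+T_a-T_1,\qquad S_x(a)=\{T^x_b\le\theta b^2\text{ for all }b\in[1,a]\}.$$

We show that $\pi$ is quasi-stationary under this constraint. As in the ballot theorems [12], the point is that the time-reversed process meets the boundary without overshoot.

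**Lemma 4.1.** *For $a\ge1$ and every non-negative Borel function $u$,*

$$\int\mathbb E\big[u(T_a^x/a^2);\,S_x(a)\big]\,\pi(dx)=a^{-p}\int u\,d\pi.\tag{4.1}$$

*Proof.* We may assume that $a>1$ and that $u$ is bounded. Set $q_b(y)=b^{-2-p}\psi(y/b^2)$. By (2.2),

$$\hat q_b(\lambda)=\Gamma(1-\alpha)\lambda^\alpha e^{-\Psi(b^2\lambda)}.$$

Consequently,

$$q_b(y)=\mathbb E\big[q_c\big(y-(T_b-T_c)\big)\big],\qquad 1\le c\le b.$$

Fix $y<\theta a^2$ and put $R_b=y-(T_a-T_{b-})$ for $1\le b\le a$. We discard the null set on which $(T_b)$ jumps at $1$ or at $a$. As $b$ runs from $a$ down to $1$, the process $q_b(R_b)$ is a bounded right-continuous martingale.

Let $\sigma=\sup\{b\in[1,a]:R_b>\theta b^2\}$, and suppose that this set is non-empty. Left-continuity in $b$ gives $R_\sigma\ge\theta\sigma^2$, so $\sigma<a$. For $b>\sigma$ we have $R_\sigma\le R_b\le\theta b^2$. Hence $R_\sigma=\theta\sigma^2$, and $q_\sigma(R_\sigma)=0$ because $\psi(\theta)=0$.

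Optional stopping therefore gives

$$q_a(y)=\mathbb E\big[\psi(R_1);\ R_b\le\theta b^2\text{ for all }b\in[1,a]\big].$$

Multiply by $u(y/a^2)$ and integrate over $y<\theta a^2$. The left side becomes $a^{-p}\int_0^\theta u\psi$. On the right side, substitute $x=y-(T_a-T_1)$. Then $R_1=x$, and the event in the expectation becomes $S_x(a)$. Dividing by $F(\theta)$ gives (4.1). ∎

*Proof of Theorem 2.1.* In view of Proposition 3.2, only sharpness remains.

Since $T_1$ has a continuous law, some function $\xi$ of $T_1$ has law $\pi$. It is $\mathcal G_1$-measurable, hence independent of $(T_a-T_1)_{a\ge1}$. Let

$$A=\inf\{a\ge1:T_a^\xi>\theta a^2\},\qquad A_n=A\wedge n.$$

We have $\{A>a\}\subset S_\xi(a)\subset\{A\ge a\}$. By (4.1) these events agree almost surely and have probability $a^{-p}$. Thus

$$\mathbb E[A_n^p]=1+p\log n.$$

The compensation argument for (2.5), started at level $1$, together with (4.1) gives

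$$\mathbb E[(T^\xi_{A_n})^\alpha]=\mathbb E[\xi^\alpha]+p\int_1^na^{p-1}\,\mathbb E\big[H(T_a^\xi/a^2);\,A>a\big]\,da\ \ge\ p\log n\int H\,d\pi.$$

Now $\tau_n=T_{A_n}$ is an $(\mathcal F(t))$-stopping time with $Y(\tau_n)=A_n$. Also $(T^\xi_{A_n})^\alpha\le\theta^\alpha+\tau_n^\alpha$. Therefore

$$\frac{\mathbb E[\tau_n^\alpha]}{\mathbb E[Y(\tau_n)^p]}\ge\frac{p\log n\int H\,d\pi-\theta^\alpha}{1+p\log n}\longrightarrow\int H\,d\pi.\qquad∎$$

*Proof of Corollary 1.2.* Here $e^{-\Psi(\lambda)}=1/\cosh\sqrt{2\lambda}$. By (2.2),

$$\hat F(\lambda)=2\sqrt{\pi/\lambda}\,\sum_{n\ge0}(-1)^ne^{-(2n+1)\sqrt{2\lambda}},$$

and termwise inversion gives the formula for $F$. Further,

$$H(x)=\frac1{\sqrt\pi}\int_0^\infty\lambda^{-1/2}e^{-\lambda x}\hat k(\lambda)\,d\lambda,\qquad \hat k(u^2/2)=\frac{\tanh u}u.$$

Substitute $\lambda=u^2/2$ and apply Theorem 1.1(i). ∎

*Proof of Theorem 1.3.* Put $P_x(a)=\mathbb P[S_x(a)]$. This is non-increasing in $x$, and (4.1) gives $\int P_x(a)\,\pi(dx)=a^{-p}$. Consequently,

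$$P_\varepsilon(a)\le a^{-p}/\pi([0,\varepsilon]),\qquad\varepsilon>0.\tag{4.2}$$

We first extend this bound to $\varepsilon=0$. Choose $\varepsilon\in(0,\theta)$ with $\Lambda:=2k(\varepsilon)>p$. Let $J$ be the first level $b\ge1$ at which $T_b-T_{b-}>\varepsilon b^2$. By (2.3), $\mathbb P[J>b]=b^{-\Lambda}$, so $\mathbb E[J^p]<\infty$. Since $T_J^0/J^2\ge\varepsilon$, the strong Markov property, scaling and (4.2) give

$$P_0(a)\le a^{-\Lambda}+\mathbb E[P_\varepsilon(a/J);\,J\le a]\le c_2a^{-p}.$$

Next choose $\delta>0$ with $c_2\pi([0,\delta])\le\frac12$. Then

$$a^{-p}=\int P_x(a)\,\pi(dx)\le\tfrac12a^{-p}+P_\delta(a),$$

so $P_\delta(a)\ge\frac12a^{-p}$.

Since $B^*(u)>b$ is equivalent to $T_b<u$, scaling gives

$$\mathbb P[\rho_\theta>s]=\mathbb P\big[T_b<\theta b^2\text{ for all }b\in[1,\sqrt s\,]\big].$$

This probability is at most $P_0(\sqrt s)$ and at least $\mathbb P[T<\delta]\,P_\delta(\sqrt s)$. Both tail estimates follow.

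As $\rho_c$ is non-decreasing in $c$, we get $\mathbb E[\rho_c^{p/2}]=\infty$ for $c\ge\theta_p$.

Finally let $c<\theta_p$, and write $F_q$ for the function $F$ with exponent $q$. We have $F_p(c)<F_p(\theta_p)$. By continuity in the exponent, $F_q(c)<F_q(\theta_p)$ for some $q\in(p,2)$. Lemma 2.2 then forces $\theta_q>c$. Thus $\mathbb P[\rho_c>s]=O(s^{-q/2})$ and $\mathbb E[\rho_c^{p/2}]<\infty$. ∎

## 5. The Integro-Differential Equation and Non-Smooth Pasting

Let $Y=B^*$ and $0<p<2$. For parameters $C$ and $t_0>0$, the OIDE of [10] reads

$$\begin{aligned}U(x)&=x^\alpha-C,&&x\ge t_0,\\ 2xU'(x)&=pU(x)+\int_0^\infty[U(x+s)-U(x)]g(s)\,ds,&&0<x<t_0.\end{aligned}\tag{5.1}$$

By a *regular solution* we mean a locally Lipschitz function on $(0,\infty)$ that is bounded near $0$ and satisfies (5.1) almost everywhere. Define

$$\mathcal C(t)=\frac1{F(t)}\int_0^tH\psi\,dx=H(t)+\frac1{F(t)}\int_0^tF\,|H'|\,dx.\tag{5.2}$$

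**Theorem 5.1.**

*(i) Equation (5.1) has a regular solution if and only if $C=\mathcal C(t_0)$. Every regular solution has a kink at $t_0$:*

$$U'(t_0+)-U'(t_0-)=\frac{\alpha\,(C-H(t_0))}{t_0}>0.$$

*(ii) The function $\mathcal C$ is strictly decreasing on $(0,\theta_p]$ and strictly increasing to infinity on $[\theta_p,\infty)$.*

*Consequently, $C$ satisfies (1.1) if and only if (5.1) has a regular solution for some $t_0$. For $C=\widehat C_p$ the only such value is $t_0=\theta_p$.*

*Proof.* By (5.2), $\mathcal C>H$ and

$$\mathcal C'=(H-\mathcal C)\,\psi/F.\tag{5.3}$$

Together with Lemma 2.2 and (5.2), this proves (ii). Since $\mathcal C(\theta_p)=\widehat C_p$, the final assertions follow from (i) and (ii).

*Necessity in (i).* Let $U$ be a regular solution and put $W(x)=U(x)-x^\alpha+C$. Then $W$ is bounded and vanishes on $[t_0,\infty)$. Integrating by parts in (5.1), we get

$$xW'(x)-\int_x^{t_0}\big(k(y-x)-\alpha\big)W'(y)\,dy=\alpha\big(H(x)-C\big),\qquad x<t_0.\tag{5.4}$$

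Multiply by $\psi(x)$ and integrate over $(\varepsilon,t_0)$, where $\varepsilon<t_0\wedge\theta_p$. Fubini's theorem and (2.1) give

$$\alpha\int_\varepsilon^{t_0}(H-C)\psi\,dx=\int_\varepsilon^{t_0}W'(y)\kappa_\varepsilon(y)\,dy,\qquad \kappa_\varepsilon(y)=\int_0^\varepsilon\big(k(y-x)-\alpha\big)\psi(x)\,dx.$$

On $[\varepsilon,t_0]$ the function $\kappa_\varepsilon$ is decreasing. It lies between $-\alpha F(\varepsilon)$ and $\kappa_\varepsilon(\varepsilon)=\varepsilon\psi(\varepsilon)$. Since $W$ is bounded, an integration by parts shows that the right side tends to $0$ with $\varepsilon$. Thus $C=\mathcal C(t_0)$.

Equation (5.4) also shows that $W'$ is continuous on $(0,t_0)$. Letting $x\uparrow t_0$ gives the formula for the kink.

*Sufficiency in (i).* Put $g_n=g\mathbf 1_{(1/n,\infty)}$ and $\Lambda_n=\int g_n$. Extend every $v\in L^\infty(0,t_0)$ by $v(x)=\alpha x^{\alpha-1}$ for $x\ge t_0$. The map that sends $v$ to the function

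$$x\mapsto\frac12\int_0^1u^{(\Lambda_n-p)/2}\int_0^\infty v(ux+s)g_n(s)\,ds\,du$$

is a contraction of $L^\infty(0,t_0)$ with ratio $\Lambda_n/(\Lambda_n+2-p)$. It preserves the bounds $0\le v\le\alpha t_0^{\alpha-1}$. Its fixed point $v_n$ is $C^1$ on $(0,t_0)$, where it satisfies

$$2xv_n'(x)+(2-p)v_n(x)=\int_0^\infty[v_n(x+s)-v_n(x)]g_n(s)\,ds.$$

Integrating in $x$, we find that a suitable primitive $U_n$ of $v_n$ satisfies

$$xv_n(x)=\alpha U_n(x)+\int_0^\infty k(s\vee\tfrac1n)\,v_n(x+s)\,ds,\qquad0<x<t_0.$$

In particular, the $U_n$ are uniformly bounded on $(0,t_0]$. Along a subsequence, $v_n$ converges weak-$*$ and $U_n$ converges locally uniformly. The limit $U$ is a regular solution of (5.1) for some real constant $C$. By necessity, $C=\mathcal C(t_0)$. ∎

**Remark 5.2.** For $p=d=1$, Theorem 5.1 gives the equivalence in [10, Theorem 1.2] without numerical input. Here $H(0+)=\infty$, so each $C>\widehat C_1$ admits exactly two values of $t_0$, as observed in [10].

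By [10, Lemmas 2.1 and 5.3], which use no numerical hypothesis, the value function for $C=\widehat C_1$ gives a regular solution pasted at the critical point $\widehat t_0$ of that paper. Hence $\widehat t_0=\theta_1$, and Theorem 1.3 settles the conjecture as stated there.

Formula (5.3) also explains why smooth pasting fails. Smooth pasting corresponds to the vanishing of the factor $H-\mathcal C$, which never happens. The optimum is located by the other factor, $\psi$.

## 6. The Exponents $p\ge2$

We follow Davis [6], using square-root boundaries as in Shepp [11]. The additional observation is that the extremal stopping times cannot distinguish $|B|$ from $B^*$.

*Proof of Theorem 1.1(ii).* Now $\alpha\ge1$. Put $\mathcal Kw=zw''+(\frac d2-z)w'+\alpha w$. With $z=|x|^2/(2t)$ we have

$$(\partial_t+\tfrac12\Delta)\,[t^\alpha w(z)]=t^{\alpha-1}\mathcal Kw(z).$$

The function $\Phi={}_1F_1(-\alpha;\frac d2;\cdot)$ satisfies $\mathcal K\Phi=0$. Hence

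$$L(t)=(1+t)^\alpha\,\Phi\Big(\frac{|B(t)|^2}{2(1+t)}\Big)$$

is a local martingale with $L(0)=1$. If $\Phi$ were positive on $[0,\infty)$, we would have $1\ge\mathbb E[L(t)]\ge c(1+t)^\alpha$ for some $c>0$ and all $t$. So $z_p$ exists.

*Upper bound.* Put $\gamma(z)=1-(z/z_p)^\alpha$. The function

$$\mathcal K\gamma(z)=\alpha-\alpha(\alpha-1+\tfrac d2)\,z_p^{-\alpha}z^{\alpha-1}$$

is non-increasing. The Wronskian $\mathcal W=z^{d/2}e^{-z}(\gamma'\Phi-\gamma\Phi')$ vanishes at $0$ and at $z_p$, and

$$\mathcal W'=z^{d/2-1}e^{-z}\,\Phi\,\mathcal K\gamma.$$

It follows that $\mathcal W\ge0$ on $[0,z_p]$ and $\mathcal K\gamma\le0$ on $[z_p,\infty)$. Thus $\gamma/\Phi$ is non-decreasing on $[0,z_p)$, with limit $\kappa=\gamma'(z_p)/\Phi'(z_p)$.

Let $w=\kappa\Phi$ on $[0,z_p]$ and $w=\gamma$ on $[z_p,\infty)$. Then $w$ is $C^1$ and piecewise $C^2$, with $w\ge\gamma$ and $\mathcal Kw\le0$. Apply Itô's formula to $(\varepsilon+t)^\alpha w\big(|B(t)|^2/(2(\varepsilon+t))\big)$. For bounded $\tau$ this gives

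$$\mathbb E\big[(\varepsilon+\tau)^\alpha-(2z_p)^{-\alpha}|B(\tau)|^p\big]\le\kappa\varepsilon^\alpha.$$

Letting $\varepsilon\downarrow0$, we obtain $\widehat C_p\le(2z_p)^{-\alpha}$.

*Lower bound.* Let $\sigma=\inf\{t:|B(t)|^2=2z_p(1+t)\}$. If $\mathbb E[\sigma^\alpha]$ were finite, dominated convergence would give $1=\mathbb E[L(\sigma)]=0$. Hence $\mathbb E[(\sigma\wedge n)^\alpha]\to\infty$.

Since $B^*(\sigma\wedge n)^2\le2z_p(1+\sigma\wedge n)$, inequality (1.1) implies

$$\mathbb E[(\sigma\wedge n)^\alpha]\le\widehat C_p\,(2z_p)^\alpha\,\mathbb E[(1+\sigma\wedge n)^\alpha].$$

By Minkowski's inequality, the ratio of the two expectations tends to $1$. Thus $\widehat C_p\ge(2z_p)^{-\alpha}$. ∎

## 7. Other Maximal Functions

In this section $d=1$.

The range $Y(t)=\sup_{u\le t}B(u)-\inf_{u\le t}B(u)$ is admissible. At time $T_a$ the Brownian motion sits at an end of its range, which gives (a) by symmetry. Also $\mathbb E[e^{-\lambda T_a}]=\cosh^{-2}(a\sqrt{\lambda/2})$; see [7]. Theorem 2.1 therefore gives the sharp constant for the range for all $0<p<2$, with

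$$k(s)=2\sum_{n\ge1}e^{-(2n-1)^2\pi^2s/2}.$$

For the one-sided maximum, the integral in Theorem 2.1 can be evaluated. Other sharp inequalities for this maximal function with $p<1$ are proved in [1].

**Corollary 7.1.** *Let $0<p<1$, and let $\zeta$ be the positive zero of the parabolic cylinder function $D_{p+1}$. Every stopping time $\tau$ satisfies*

$$\mathbb E[\tau^{p/2}]\le\frac{p\,\Gamma(\frac{1-p}2)}{\sqrt2\,\Gamma(1-\frac p2)\,\zeta^{p+1}}\ \mathbb E\Big[\big(\sup_{u\le\tau}B(u)\big)^p\Big],$$

*and the constant is optimal.*

*Proof.* The process $Y(t)=\sup_{u\le t}B(u)$ is admissible, with $\Psi(\lambda)=\sqrt{2\lambda}$ and $k(s)=(2\pi s)^{-1/2}$. Therefore

$$H(z^{-2})=\beta z^{1-p},\qquad\beta=\frac{\Gamma(\frac{1-p}2)}{\sqrt2\,\Gamma(1-\frac p2)}.$$

The functions $E_\nu(z)=e^{-z^2/4}D_\nu(z)$ satisfy $E_\nu'=-E_{\nu+1}$ and $E_{\nu+1}=zE_\nu-\nu E_{\nu-1}$. Moreover,

$$E_{p-1}(z)=\frac1{\Gamma(1-p)}\int_0^\infty w^{-p}e^{-(z+w)^2/2}\,dw.$$

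Comparing Laplace transforms shows that $F(x)$ is a constant multiple of $x^{-1/2}\int_0^\infty w^{-p}e^{-(1+w)^2/(2x)}dw$. Hence, for some $c>0$,

$$F(z^{-2})=cz^pE_{p-1}(z),\qquad\frac d{dz}F(z^{-2})=-cz^{p-1}E_{p+1}(z).$$

The zeros of $D_{p+1}$ are simple. By Lemma 2.2 there is therefore exactly one positive zero $\zeta$, and $\theta=\zeta^{-2}$. Since $\zeta E_p(\zeta)=pE_{p-1}(\zeta)$, we get

$$\int H\,d\pi=\frac{\beta\int_\zeta^\infty E_{p+1}(z)\,dz}{\zeta^pE_{p-1}(\zeta)}=\frac{\beta E_p(\zeta)}{\zeta^pE_{p-1}(\zeta)}=\frac{\beta p}{\zeta^{p+1}}.\qquad∎$$

**Remark 7.2.** We do not determine the best constant in the opposite inequality $\mathbb E[B^*(\tau)^p]\le C\,\mathbb E[\tau^{p/2}]$. There, waiting for the next record carries a cost, so the reduction to the process $(T_a)$ is not available.
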